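\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\E}{\epsilon}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Imag}{\operatorname{Im}}

\begin{document}
\title{On displaceable special Lagrangian submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An unobstructed Lagrangian submanifold with zero Maslov class has non-zero Floer cohomology, and hence cannot be displaced by a Hamiltonian isotopy. We show that in the obstructed case this conclusion fails even for special Lagrangian submanifolds. We construct compact embedded special Lagrangian submanifolds of arbitrarily small displacement energy in a flat six-torus, and in a simply connected projective Calabi-Yau threefold with a Ricci-flat metric.

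The examples come from a general criterion in terms of a simple tangency between two special Lagrangian submanifolds. The proof moves them close to a singular Lagrangian which has a loose Legendrian link, and then displaces the latter. Their Hochschild Floer homology vanishes, while their cyclic Floer homology does not.
\end{abstract}
\maketitle

\section{Introduction}
Let $L$ be a closed relatively spin Lagrangian submanifold whose Maslov class is zero. If $L$ is unobstructed in the sense of Fukaya, Oh, Ohta and Ono \cite{FOOO}, then its Floer cohomology is non-zero, so $L$ meets its image under every Hamiltonian isotopy. In order to remove the assumption of unobstructedness, Cho \cite{C} studied the Hochschild and cyclic homology of the curved $A_\infty$-algebra of $L$. He proved that the former vanishes when $L$ is displaceable, and that the latter is non-zero when the Maslov class is zero. He asked whether cyclic homology also vanishes for displaceable $L$, which would imply that zero Maslov class alone prevents displacement.

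In $\CC^n$ this last statement is the Maslov class conjecture. It holds under various topological assumptions on $L$ (see \cite{V}, \cite{FOOO}, \cite{Fu}, \cite{I}, \cite{Li}). But Ekholm, Eliashberg, Murphy and Smith \cite{EEMS} found a Lagrangian $S^1\times S^2$ in $\CC^3$ with zero Maslov class, so it is false in general.

That example is null-homologous, and it is far from the Lagrangians which give the condition its meaning in mirror symmetry. These are the special Lagrangian submanifolds of a compact Calabi-Yau manifold. They have constant phase, represent non-zero homology classes, and minimize volume \cite{HL}. When unobstructed they have strong intersection properties, on which the work of Thomas and Yau \cite{TY} is based. It remains to ask whether a special Lagrangian submanifold can be displaced at all. To our knowledge no example was known. We show that it can, and with arbitrarily small displacement energy $e$.

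\begin{theorem}\label{thm:main}
Let $M$ be the flat torus $\CC^3/\ZZ[i]^3$, or the simply connected projective Calabi-Yau threefold of section \ref{sec:schoen} with a suitable Ricci-flat K\"ahler metric. Then $M$ contains compact connected embedded special Lagrangian submanifolds $L_1,L_2,\ldots$, all in one homology class, such that each $L_k$ is displaceable by a Hamiltonian isotopy and $e(L_k)\to0$.
\end{theorem}

Products with flat tori give examples in every complex dimension $n\geq3$. Three is the lowest possible dimension. Indeed, a Lagrangian surface with zero Maslov class in a Calabi-Yau surface bounds no non-constant holomorphic disc for a generic almost complex structure, and is non-displaceable by \cite{Ch}.

Theorem \ref{thm:main} follows from a criterion which applies in any Calabi-Yau threefold. A \emph{fold} is the simplest kind of tangency of two Lagrangians, the one at which two intersection points are born (Definition \ref{def:fold}).

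\begin{theorem}\label{thm:crit}
Let $A$ and $B$ be compact connected special Lagrangian submanifolds of the same phase in a compact Calabi-Yau threefold, and suppose that both are graph manifolds. Assume that each point of $A\cap B$ is a transverse intersection or a fold, that there is at least one fold, and that $A$ has a special Lagrangian deformation which opens every fold. Then there are compact connected embedded special Lagrangian submanifolds $L_k$ which converge to $A+B$ as currents and satisfy $e(L_k)\to 0$.
\end{theorem}

Hence no extension of Floer theory to obstructed Lagrangians can both vanish on displaceable Lagrangians and be non-zero on all special ones. For the theories of \cite{C} we obtain the following.

\begin{corollary}\label{cor:floer}
The special Lagrangian submanifolds of Theorem \ref{thm:main} are obstructed. Their Hochschild and Chevalley-Eilenberg Floer homologies vanish, and their cyclic Floer homology is non-zero.
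\end{corollary}

We explain the idea of the proof. Opening a fold creates two intersection points joined by a small bigon. We smooth both of them by Joyce's gluing theorem \cite{J1}, \cite{J2}. The bigon becomes a small disc of Maslov index zero, and its area is the only obstacle to degenerating the Lagrangian along this disc. We show that a Hamiltonian isotopy can enlarge the surroundings of the disc while keeping its area fixed. In the limit of small area we reach a fixed singular Lagrangian, whose singular points have loose Legendrian links. We then show that one such point suffices to remove any number of circles of clean intersection with another Lagrangian.

The last step uses Murphy's $h$-principle \cite{Mu1}. The idea of enclosing intersection points, together with a loose end, in a subcritical domain is due to Eliashberg and Murphy \cite{EM}, and conical points with loose links appear in \cite{EM} and \cite{EEMS}. Those papers remove double points by regular homotopies, whereas we need an ambient Hamiltonian isotopy. For earlier displacement results of a flexible nature, see \cite{LS} and \cite{Mu2}. The role of small discs as obstructions in special Lagrangian geometry is discussed by Joyce in \cite{J3}.

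Our examples have large first Betti number, and we leave the following open.
\begin{ques}
Is there a displaceable special Lagrangian $S^1\times S^2$ in a compact Calabi-Yau threefold? Does a quintic threefold contain a displaceable special Lagrangian submanifold?
\end{ques}

The paper has the following plan. In section 2, we collect what we need about Lagrangian surgery, special Lagrangian connected sums and loose Legendrians. In section 3, we introduce pinch points and use them to remove intersections. In section 4, we show that the surgery of an opened fold is displaceable, and prove Theorem \ref{thm:crit}. In section 5, we construct the examples and prove Theorem \ref{thm:main} and Corollary \ref{cor:floer}.

\section{Geometric setup}
Throughout, $(M,\omega)$ is a symplectic manifold of dimension six. We identify $\CC^3$ with $T^*\RR^3$ by $z=x+iy$, and write $x=(x_1,x')$, $y=(y_1,y')$. For a function $H$ on a domain in $\RR^3$, we set
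$$\Gamma(H)=\{y=dH(x)\},\qquad \Gamma^{\pm}(H)=\Gamma(H)\cup\Gamma(-H).$$

\subsection{Displacement energy}
All Hamiltonians have compact support. For a compact set $K\subset M$, the displacement energy $e(K)$ is the infimum of the Hofer norms $\|\phi\|$ of Hamiltonian diffeomorphisms with $\phi(K)\cap K=\emptyset$. It is invariant under Hamiltonian diffeomorphisms. We will often use the following fact: if $e(K)<\E$, then $e(K')<\E$ for every compact $K'$ in a sufficiently small neighborhood of $K$.

\begin{lemma}\label{lem:ext}
Let $\iota_\tau:Q\to M$ be a family of Lagrangian immersions of a closed manifold, whose only multiple points are transverse double points. Suppose that $\omega(\partial_\tau\iota_\tau,d\iota_\tau(\cdot))=dh_\tau$, where $h_\tau$ takes equal values at the two preimages of each double point. Then the sets $\iota_\tau(Q)$ are related by a Hamiltonian isotopy of $M$.
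\end{lemma}
\begin{proof}
By the assumption at the double points, $h_\tau$ extends to a smooth family of functions on $M$. Its Hamiltonian vector field differs from $\partial_\tau\iota_\tau$ by a vector field tangent to the immersion. Hence its flow takes $\iota_0(Q)$ to $\iota_\tau(Q)$.
\end{proof}

\subsection{Lagrangian surgery}\label{sec:surgery}
We recall the surgery of Polterovich \cite{P}, keeping track of its flux. Let $(\Pi_0,\Pi_1)$ be an ordered pair of transverse Lagrangian planes. It can be identified with $(\RR^3,i\RR^3)$ by a linear symplectic map, uniquely up to $GL(3,\RR)$. Take an embedded curve $\gamma$ in the closed first quadrant of $\CC\setminus\{0\}$ which agrees with the two positive half-axes outside a compact set. The standard handle is $\gamma\cdot S^2$, where $S^2\subset\RR^3$ is the unit sphere.

A \emph{neck} for $(\Pi_0,\Pi_1)$ is an embedded Lagrangian joined to the standard handle by a compactly supported Lagrangian isotopy. As the handle is $O(3)$-invariant, this notion does not depend on the identification. The radial Liouville form has a primitive on a neck, which is constant on each of the two ends. We call the difference of the two constants the \emph{jump}, and we call the neck \emph{neutral} if its jump is zero.

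Let $X\subset M$ be a closed immersed Lagrangian with only transverse double points, and fix an order of the two sheets at each of them. A \emph{surgery} of $X$ is obtained by choosing a Darboux ball at each double point in which the sheets are planes, and replacing them by a neck. It is \emph{neutral} if all its necks are. A change of chart takes small necks to necks, because the transition map is joined to its linear part by rescaling. It also preserves jumps, because the two Liouville forms differ by the differential of a function vanishing on both sheets.

\begin{lemma}\label{lem:neck}
\begin{enumerate}
\item Neutral surgeries exist with arbitrarily small necks, and any two neutral surgeries of $X$ are Hamiltonian isotopic.
\item Let $N^t$, $t>0$, be a smooth family of surgeries of $X$ whose necks shrink to the double points, and whose jumps tend to zero, as $t\to0$. Then the $N^t$ are Hamiltonian isotopic to Lagrangians which converge to a fixed neutral surgery.
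\end{enumerate}
\end{lemma}
\begin{proof}
Since $H^1_c(S^2\times\RR;\RR)=\RR$, an isotopy of necks is induced by a compactly supported Hamiltonian exactly when the jump is constant. The jump can be adjusted as follows. Take a spherical shell in $\Pi_1$ lying outside the non-planar part of the neck, and a function $\beta$ which is $0$ inside the shell and $1$ outside. Replace $\Pi_1$ by the graph of $c\,d\beta$, using $\Pi_0$ as the fibre direction. The result is embedded, and the jump changes by $\pm c$.

Thus any compact family of necks can be made neutral, without changing the members which were already neutral. Dilation preserves neutrality and moves the family into any given ball. This proves (1).

For (2), fix a small shell at each double point and a small $t_0$. For $t\leq s\leq t_0$, adjust $N^s$ in these shells so that it has the same jumps as $N^t$. This gives a Hamiltonian isotopy from $N^t$ to an adjustment of $N^{t_0}$. As $t\to0$, the latter converges to the neutral adjustment of $N^{t_0}$.
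\end{proof}

\subsection{Special Lagrangian connected sums}
A Calabi-Yau threefold is a compact Ricci-flat K\"ahler threefold $(M,\omega)$ with a parallel holomorphic volume form $\Omega$. A Lagrangian submanifold is \emph{special} if $\Imag\Omega$ vanishes on it.

Any two Lagrangian planes in a Hermitian three-space can be written in a unitary frame as
$$\Pi_0=\RR^3,\qquad \Pi_1=\diag(e^{i\theta_1},e^{i\theta_2},e^{i\theta_3})\RR^3,\qquad 0\leq\theta_j<\pi.$$
We call the $\theta_j$ the angles from $\Pi_0$ to $\Pi_1$. If both planes are special, their sum lies in $\pi\ZZ$. If the planes are also transverse, the sum is $\pi$ for one order and $2\pi$ for the other. We call the first one the \emph{Lawlor order}. Lawlor's special Lagrangian cylinder asymptotic to the two planes becomes, after its ends are cut off, a neck for this order. This is clear for equal angles, where it has the form $\gamma\cdot S^2$, and follows in general by deforming the angles.

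\begin{theorem}[Joyce \cite{J1}, \cite{J2}]\label{thm:joyce}
Let $A,B$ be compact connected special Lagrangian submanifolds of a Calabi-Yau threefold which meet transversely. Suppose that the Lawlor order is $(A,B)$ at some intersection point and $(B,A)$ at another. Then for small $t>0$ there are compact connected embedded special Lagrangian submanifolds $L^t$, converging to $A+B$ as currents when $t\to 0$.

Moreover $L^t$ is Hamiltonian isotopic to $N^t$, where $N^t$ is a family of surgeries of $A\cup B$ for the Lawlor order as in Lemma \ref{lem:neck} (2).
\end{theorem}
The first assertion is \cite[Theorem 9.7]{J2}. Its balancing condition asks for positive weights at the intersection points with equal totals for the two orders, and these exist when both orders occur. The second assertion is how $L^t$ is constructed in \cite[sections 5--7]{J1}. There $N^t$ is made by gluing in Lawlor cylinders scaled by $t$, and $L^t$ is the graph of an exact $1$-form in a Lagrangian neighborhood of $N^t$.

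\subsection{Loose Legendrians}
We refer to \cite{Mu1} and \cite[section 7.7]{CE} for the definition of a loose Legendrian. The only instance that we need is the following. Consider the Legendrian curve in $J^1\RR$ given by
\begin{equation}\label{eq:curve}
c(s)=\big(s^2,\ \tfrac12(3s-5s^3),\ s^3-s^5\big).
\end{equation}
Its front has one cusp and one transverse crossing, and it has one Reeb chord. Suppose that a contact $5$-manifold contains an open subset isomorphic to $J^1(\RR\times S^1)$, which meets a connected Legendrian $\Lambda$ exactly in $c\times S^1$. Then $\Lambda$ is loose. The size condition for a loose chart holds here because the fibres of $T^*S^1$ are unbounded.

\begin{theorem}[Murphy \cite{Mu1}]\label{thm:murphy}
Let $\Lambda$ be a closed connected loose Legendrian in a contact $5$-manifold $Y$. If $\Lambda$ is smoothly isotopic into an open set $O\subset Y$, then a compactly supported contact isotopy of $Y$ takes $\Lambda$ into $O$.
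\end{theorem}
This combines the two parts of \cite[Theorem 7.19]{CE}. The smooth isotopy lifts to a formal Legendrian isotopy. By the existence part, its end is formally isotopic to a loose Legendrian in $O$. By the uniqueness part, this Legendrian is Legendrian isotopic to $\Lambda$.

\section{Pinch points and removal of intersections}
In this section, we introduce a Lagrangian singularity and show that it can absorb circles of intersection.

\subsection{Pinch points}
Let $P\subset T^*\RR^3$ be the closure of $\Gamma^\pm(H)$ for
\begin{equation}\label{eq:pinch}
H(x)=x_1^{3/2}\big(|x'|^2-x_1\big),\qquad x_1>0.
\end{equation}
It is parametrized by $(s,x')\in\RR\times\RR^2$ as
\begin{equation}\label{eq:param}
x_1=s^2,\qquad y_1=\tfrac12\big(3s|x'|^2-5s^3\big),\qquad y'=2s^3x'.
\end{equation}
This map is injective, and it is an immersion except at the origin. The set $P$ is invariant under the Liouville vector field
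\begin{equation}\label{eq:Z}
Z_P=\tfrac15\big(2x_1\partial_{x_1}+3y_1\partial_{y_1}+x'\partial_{x'}+4y'\partial_{y'}\big).
\end{equation}
The space of non-constant trajectories of $Z_P$ is a contact $5$-sphere, in which $P$ defines a Legendrian $2$-sphere $\Lambda_P$.

\begin{lemma}\label{lem:loose}
The trajectories with $x'\neq0$ form an open set isomorphic to $J^1(\RR\times S^1)$, which meets $\Lambda_P$ in $c\times S^1$.
\end{lemma}
\begin{proof}
Each such trajectory crosses $\{|x'|=1\}$ once. On this hypersurface write $x'=(\cos\vartheta,\sin\vartheta)$ and $y'dx'=p\,d\vartheta$, and put $\zeta=(2x_1y_1+x'\cdot y')/5$. Up to sign, the Liouville form restricts to
$$\tfrac15\big(3y_1dx_1-2x_1dy_1+4y'dx'-x'dy'\big)=y_1dx_1+p\,d\vartheta-d\zeta.$$
On $P$, (\ref{eq:param}) gives $p=0$ and $(x_1,y_1,\zeta)=c(s)$.
\end{proof}

\begin{definition}
A \emph{pinched Lagrangian} is a compact set $L\subset M$ which is a Lagrangian submanifold outside finitely many points, near each of which $(M,L)$ is symplectomorphic to a neighborhood of the origin in $(T^*\RR^3,P)$. These points are called \emph{pinch points}, and their complement in $L$ is the regular part.
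\end{definition}

\subsection{Removal of circles}
\begin{prop}\label{prop:remove}
Let $K$ and $L$ be pinched Lagrangians. Suppose that $L$ has at least one pinch point and that its regular part is connected. Assume that $K\cap L$ is a finite union of circles in the regular parts, along which the intersection is clean, and which have trivial normal bundles in $K$. Then for every $\E>0$ there is a Hamiltonian diffeomorphism $\phi$ with $\|\phi\|<\E$ and $\phi(L)\cap K=\emptyset$.
\end{prop}
\begin{proof}
Fix one of the circles $C$ and a pinch point $o$ of $L$. We will find $\phi$ of arbitrarily small norm, equal to the identity near the other circles, with $\phi(L)\cap K=(L\cap K)\setminus C$. The pair $(K,\phi(L))$ again satisfies the assumptions, so the proposition follows by induction.

\smallskip
\emph{Step 1: a Liouville domain containing $C$ and $o$.}
By the normal form for clean intersections \cite{Poz}, a neighborhood of $C$ is modeled on $T^*S^1\times\CC^2$, with
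$$K=S^1\times\RR^2,\qquad L=S^1\times i\RR^2.$$
Let $(p,w)$ be the coordinates on $\RR\times\CC^2$, where $p$ is the fibre coordinate of $T^*S^1$. Near $C$ we take the Liouville field $Z=p\,\partial_p+\frac12 w\,\partial_w$, which is tangent to both $K$ and $L$. Near $o$ we take $Z=Z_P$.

Choose an embedded arc $\ell\subset L$ from $C$ to $o$ whose interior avoids $K$ and the pinch points. We arrange that it follows a trajectory of $Z$ near each end, and that near $o$ this trajectory lies in $\{x'=0\}$.

We extend $Z$ along $\ell$. In a Weinstein neighborhood of a tube around the interior of $\ell$ in $L$, the Liouville forms vanishing on $L$ are those of the form $\lambda_{can}+dF$ with $F|_L=0$. The Liouville field of such a form is tangent to $L$. Its restriction to $L$ is determined by the fibre derivative of $F$ along $L$, and can be prescribed arbitrarily. So we can extend $Z$ to a Liouville field near
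$$S=C\cup\ell$$
which is tangent to $L$ and to $\ell$, and has a single zero in the interior of $\ell$. We choose its eigenvalues on $TL$ at this zero to be $-1$ along $\ell$ and $\frac12,\frac12$ in the other directions. The remaining eigenvalues are then $2,\frac12,\frac12$. Hence the zero is hyperbolic, and its stable manifold is the interior of $\ell$.

Take a small tubular neighborhood $W_C$ of $C$ and a small ball around $o$, with $Z$ pointing outward along their boundaries. Join them by a thin $1$-handle along $\ell$, as in Morse theory. We obtain a compact domain $W$ such that $Z$ points outward along $Y=\partial W$, and every trajectory in $W\setminus S$ leaves through $Y$. We use the flow $Z^r$ of $Z$ to write
$$W\setminus S=Y\times(-\infty,0],\qquad W_r=Z^r(W)\quad(r\leq0).$$
For $E\subset Y$ we put $\cone(E)=E\times(-\infty,0]$. Then
\begin{equation}\label{eq:cones}
K\cap W=C\cup\cone(\Lambda_K),\qquad L\cap W=S\cup\cone(\Lambda_L)
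\end{equation}
for disjoint closed connected Legendrians $\Lambda_K,\Lambda_L\subset Y$.

\smallskip
\emph{Step 2: properties of $\Lambda_L$.}
The trajectories which start at $o$ and have $x'\neq0$ there all avoid $\ell$. They form an open subset of $Y\setminus\Lambda_K$. By Lemma \ref{lem:loose}, $\Lambda_L$ is loose in $Y\setminus\Lambda_K$.

Next, $\partial W_C=S^1\times S^4$, where $S^4$ is a sphere in the $(p,w)$-space. It meets $K$ and $L$ in $S^1\times c_K$ and $S^1\times c_L$, where the circles $c_K$ and $c_L$ lie in $\{0\}\times\RR^2$ and $\{0\}\times i\RR^2$. The circle $c_L$ bounds the disc $\{p\geq0,\ w\in i\RR^2\}\cap S^4$, which misses $c_K$. So $S^1\times c_L$ lies in an open set $V\cong S^1\times\RR^4$ disjoint from $K$.

The manifold $Y$ is the connected sum of $\partial W_C$ with $S^5$, taken at a point of $V$. Therefore $\Lambda_L$ lies in the open subset $V\# S^5\cong S^1\times\RR^4$ of $Y\setminus\Lambda_K$. Let $\Delta$ be its core circle. Then $\Lambda_L$ is smoothly isotopic in $Y\setminus\Lambda_K$ into any neighborhood of $\Delta$.

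\smallskip
\emph{Step 3: general position.}
The compact set $S\cup\cone(\Delta)$ is a finite union of manifolds of dimension at most two, and it meets $K$ only along $C$. Choose finitely many Hamiltonians supported in the interior of $W$ whose vector fields span $TM$ along $C$. Since $2+3<6$, Sard's theorem shows that the time-one map $\chi$ of a generic small linear combination moves $S\cup\cone(\Delta)$ off $K$. By compactness there are a neighborhood $O\subset Y\setminus\Lambda_K$ of $\Delta$ and a number $R'>0$ with
\begin{equation}\label{eq:chi}
\chi\big(W_{-R'}\cup\cone(O)\big)\cap K=\emptyset.
\end{equation}

\smallskip
\emph{Step 4: the isotopy.}
By Step 2 and Theorem \ref{thm:murphy}, there is a contact isotopy with compact support in $Y\setminus\Lambda_K$ which takes $\Lambda_L$ into $O$. Let $k_\tau$ be its contact Hamiltonian, so that $e^rk_\tau$ generates its lift to the symplectization of $Y$.

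For large $R''$, choose a function $\beta:\RR\to[0,1]$ with compact support in $(-\infty,0)$ which equals $1$ on $[-R'',-1]$. Let $\phi_1$ be the time-one map of $\beta(r)e^rk_\tau$. By (\ref{eq:cones}) it is the identity near $K$, so $\phi_1(L)\cap K=L\cap K$.

Along this flow, $|\dot r|$ is $\beta$ times the absolute value of the Reeb derivative of $k_\tau$. Hence $r$ changes by at most a constant $b$ which is independent of $\beta$. Put $R=1+b$. A trajectory which ends in $\{-R''+b\leq r\leq-R\}$ stays in the region where $\beta=1$, and there the flow is the lift of the contact isotopy. If we take $R''\geq R+R'+b$, it follows that
\begin{equation}\label{eq:inside}
\phi_1(L)\cap W_{-R}\subset Z^{-R}\big(W_{-R'}\cup\cone(O)\big).
\end{equation}

The map $\phi_2=Z^{-R}\circ\chi\circ Z^{R}$ is a Hamiltonian diffeomorphism supported in the interior of $W_{-R}$. We have $K\cap W_{-R}=Z^{-R}(K\cap W)$. Thus (\ref{eq:chi}) and (\ref{eq:inside}) show that $\phi_2\phi_1(L)$ does not meet $K$ in $W_{-R}$. Outside $W_{-R}$ the intersection is unchanged. So $\phi_2\phi_1$ removes exactly the circle $C$.

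Finally, by (\ref{eq:cones}), the conjugate $Z^{-r}\circ\phi_2\phi_1\circ Z^{r}$ has the same property for every $r\geq0$. Its Hofer norm is $O(e^{-r})$.
\end{proof}

\section{Folds and displacement}
In this section, we show that the surgery of an opened fold is Hamiltonian isotopic into a small neighborhood of a displaceable pinched Lagrangian.

\subsection{Folds}
\begin{definition}\label{def:fold}
Two Lagrangian sheets $S_0,S_1$ through a point $o$ have a \emph{fold} at $o$ if their tangent planes meet in a line and their contact has order exactly two. This means that if we write $S_j=\Gamma(f_j)$ in a Darboux chart, then the Hessian of $f_1-f_0$ has a one-dimensional kernel, along which the third derivative is non-zero. A smooth deformation with parameter $\kappa\geq0$ \emph{opens} the fold if, for small $\kappa>0$, the sheets meet near $o$ in exactly two points, both transverse.
\end{definition}

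Fix a compatible almost complex structure. At a fold, the angles from $S_0$ to $S_1$ are $0,\theta_2,\theta_3$ with $0<\theta_2,\theta_3<\pi$. For $a\geq0$ we put
$$g_a(x)=x_1^3+ax_1^2+|x'|^2.$$
If $a>0$, this function has a local minimum at $x=0$ and one saddle point.

\begin{lemma}\label{lem:normal}
Suppose that a deformation opens a fold. For small $\kappa\geq0$ there are Darboux charts of fixed size, converging smoothly as $\kappa\to0$, in which
$$S_0=\Gamma(-g_{a_0}),\qquad S_1=\Gamma(g_{a_0}).$$
Here $a_0=a_0(\kappa)$ is positive for $\kappa>0$ and tends to $a_0(0)=0$. The angles from $S_0$ to $S_1$ are close to $0,\theta_2,\theta_3$ at the minimum $p$, and close to $\pi,\theta_2,\theta_3$ at the saddle $q$.
\end{lemma}
\begin{proof}
Choose a Darboux chart, unitary at $o$, in which the tangent planes are
$$T_oS_0=\diag(1,e^{-i\theta_2/2},e^{-i\theta_3/2})\RR^3,\qquad T_oS_1=\diag(1,e^{i\theta_2/2},e^{i\theta_3/2})\RR^3.$$
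Then $S_j=\Gamma(f_j)$, and the Hessian of $f_1-f_0$ at $o$ is positive semi-definite. After translating the fibres by $-d(f_0+f_1)/2$, we may assume that $f_0=-f_1$.

By the versal unfolding of the singularity $x_1^3+|x'|^2$, there are base coordinates depending smoothly on $\kappa$ in which $f_1=x_1^3-\mu(\kappa)x_1+|x'|^2$ up to a constant. Since the fold is opened, $\mu(\kappa)>0$ for small $\kappa>0$. A translation of $x_1$ turns this function into $g_{a_0}$ with $a_0=\sqrt{3\mu}$. We lift these changes of coordinates to the cotangent bundle.

The transverse pairs of planes near $(T_oS_0,T_oS_1)$ form two local components, according to the sign of the small eigenvalue of the Hessian. Diagonal examples show that the first angle is near $0$ when this eigenvalue is positive, and near $\pi$ when it is negative.
\end{proof}

We call a function on a closed manifold \emph{round} if it is Morse-Bott and its critical set consists of circles. On the product of a surface and a circle, the pullback of a Morse function on the surface is round.

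\begin{theorem}\label{thm:fold}
Let $Q$ be a closed orientable $3$-manifold which has a round function, and let $\iota_\kappa:Q\to M$, $\kappa\geq0$, be a smooth family of Lagrangian immersions. Suppose that $X=\iota_0(Q)$ is connected, that its multiple points are folds $o_1,\ldots,o_m$ with $m\geq1$, and that the family opens every fold.

Order the sheets at each $o_j$, and let $p_j,q_j$ be the double points given by Lemma \ref{lem:normal}. Let $L_\kappa$ be a neutral surgery of $\iota_\kappa(Q)$, for the chosen order at each $p_j$ and any order at each $q_j$. Then $e(L_\kappa)\to0$ as $\kappa\to0$.
\end{theorem}

The proof is given in section \ref{sec:pf}, after two preparations.

\subsection{A perturbation with circle intersections}
\begin{lemma}\label{lem:psi}
In the situation of Theorem \ref{thm:fold}, there are Hamiltonian diffeomorphisms $\psi$ of arbitrarily small norm such that $\psi(X)\cap X$ is a finite union of circles of clean intersection, none of which contains a point $o_j$ or $\psi(o_j)$.
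\end{lemma}
\begin{proof}
Take a round function on $Q$ for which $0$ is a regular value attained on every component. After composing it with a diffeomorphism, we may assume that it equals $x_2$ near both preimages of each $o_j$, in the chart where $X=\Gamma^\pm(g_0)$. Extend it to a function $F$ on $M$ which equals $x_2$ near each $o_j$, and is constant on the fibres of a Weinstein neighborhood near each critical circle.

Let $\psi_\delta$ be the time $\delta$ map of $F$, with the sign chosen so that it adds $\delta$ to $y_2$ near $o_j$. For small $\delta>0$, the intersection $\psi_\delta(X)\cap X$ consists of the critical circles, which are clean, and of intersections between different sheets near the $o_j$. These last are given by $2\,dg_0=\pm\delta\,dx_2$. So there are two of them for each $j$, lying over $x=(0,\pm\delta/4,0)$. Each belongs to exactly one sheet of $X$ and one sheet of $\psi_\delta(X)$.

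At such a point the difference of the generating functions is, up to sign, $2x_1^3+2|x'|^2\mp\delta x_2$. Add $\eta x_1\beta(x)$ to this function, where $\beta$ is a bump function equal to $1$ near its critical point. For small $\eta>0$ there is no critical point left. This change is induced by an arbitrarily small Hamiltonian isotopy supported near the intersection point. Composing $\psi_\delta$ with these isotopies gives $\psi$.
\end{proof}

\subsection{Degeneration to a pinch point}
Fix a smooth function $\rho:(1,\infty)\to(0,1]$ such that $\log\rho$ is concave and non-decreasing, and
$$\rho(t)=(t^2-1)^{3/2}\ \text{ near }t=1,\qquad \rho(t)=1\ \text{ for }t\geq2.$$
For $\xi\in\RR^3$ write $t=|\xi|$, so that $g_1(\xi)=t^2+\xi_1^3$. For $0<R\leq1$ define
$$H_R(\xi)=\rho(t/R)\,(t^2+\xi_1^3),\qquad t>R,$$
and let $X_R$ be the closure of $\Gamma^\pm(H_R)$. It agrees with $\Gamma^\pm(g_1)$ over $\{t\geq2R\}$. Its two sheets are joined over the sphere $t=R$.

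\begin{lemma}\label{lem:model}
\begin{enumerate}
\item For $R<1$, $X_R$ is an immersed Lagrangian with exactly one double point, which is transverse. The corresponding critical value $v(R)$ of $H_R$ is smooth, positive and non-increasing in $R$. It equals $4/27$ for $R\leq1/3$ and tends to $0$ as $R\to1$.
\item For small $R$, $X_R$ is obtained from $\Gamma^\pm(g_1)$ by inserting a neutral neck at the minimum, for the order $(\Gamma(-g_1),\Gamma(g_1))$.
\item $X_1$ is an embedded Lagrangian except for one pinch point.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $u=t^2/R^2-1$. Near the sphere $u=0$, the set $X_R$ is parametrized by the hypersurface $\{s^2=u(\xi)\}$ via
$$y=\tfrac32\,s\,g_1\,du+s^3\,dg_1.$$
This is an immersion at $s=0$ wherever $g_1\neq0$. On the sphere we have $g_1\geq R^2-R^3$. So $g_1$ is positive there, except when $R=1$ and $\xi=(-1,0,0)$.

The double points of $X_R$ are the critical points of $H_R$. Suppose that $\xi'\neq0$. If $\xi_1\neq0$, the derivative of $H_R$ along the sphere through $\xi$ is non-zero. If $\xi_1=0$, the radial derivative is positive. So all critical points lie on the $\xi_1$-axis. On the positive half-axis $H_R$ is strictly increasing. On the negative half-axis it equals
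$$\rho(t/R)\,t^2(1-t).$$
This has negative derivative where $t\geq1$ and $t>R$. If $R<1$, its logarithm has negative second derivative on $(R,1)$ and tends to $-\infty$ at both ends. Thus there is exactly one critical point for $R<1$, and none for $R=1$. It is non-degenerate, since $\xi_1^3$ has a non-degenerate minimum on each sphere at the negative pole. The statements about $v(R)$ follow from the formula, because $t^2(1-t)$ has its maximum $4/27$ at $t=2/3$. This proves (1).

For (2), rescale $\xi$ and $y$ by $1/R$ and let $R\to0$. The limit is the closure of $\Gamma^\pm(\rho(t)t^2)$. It has the form $\gamma\cdot S^2$, for an embedded curve $\gamma$ in the right half-plane joining the rays of slopes $-2$ and $2$. So it is a neck for the stated order. The same then holds for $X_R$ with small $R$, in Morse coordinates for $g_1$. The primitive $\pm H_R$ of $y\,d\xi$ equals $\pm g_1$ on the ends, and $g_1(0)=0$. Hence the neck is neutral.

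For (3), use $(u,\xi')$ as coordinates near $(-1,0,0)$. There
$$g_1=1+u-(1+u-|\xi'|^2)^{3/2}=d\,|\xi'|^2-c\,u,$$
for smooth functions $c,d$ with values $\frac12$ and $\frac32$ at the origin. In the coordinates $x_1=c^{2/5}u$ and $x'=d^{1/2}c^{-3/10}\xi'$, the function $H_1=u^{3/2}g_1$ becomes (\ref{eq:pinch}). The same argument applies to any positive multiple of $H_1$.
\end{proof}

We will use rescaled copies of these models. For $a>0$, the substitution $x_1=a\xi_1$, $x'=a^{3/2}\xi'$ gives $g_a(x)=a^3g_1(\xi)$. We write $t_a(x)=|\xi|$. The function
$$\rho(t_a/R)\,g_a=a^3H_R(\xi)$$
has critical value $a^3v(R)$ when $R<1$. Over $\{t_a\leq2\}$, both $x$ and the differential of this function tend to zero as $a\to0$, uniformly in $R$.

\subsection{Proof of Theorem \ref{thm:fold}}\label{sec:pf}
Fix $\E>0$, and choose $\psi$ as in Lemma \ref{lem:psi} with $\|\psi\|<\E/2$. There is a closed neighborhood $N$ of $\{o_1,\ldots,o_m\}$ such that
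\begin{equation}\label{eq:N}
\psi(N)\cap(X\cup N)=\emptyset,\qquad N\cap\psi(X)=\emptyset.
\end{equation}

\smallskip
\emph{Step 1: a family of modifications.}
We describe it in the chart of Lemma \ref{lem:normal} at one fold, and do the same at each of the others. Choose a bump function $\beta(x)$, equal to $1$ near $0$, with such small support that the part of $X$ over it lies in the interior of $N$. For $0\leq a_0\leq a\leq a_1$, put
$$\tilde g_a=g_{a_0}+(a-a_0)\,\beta\, x_1^2.$$
Fix $a_1>0$ so small that the following hold for all these parameters with $a>0$. The function $\tilde g_a$ has no critical points other than the two of $g_a$, and $\beta=1$ near $\{t_a\leq2\}$. Moreover, for $0<R\leq1$ and small $\kappa$, the closure of
\begin{equation}\label{eq:mod}
\Gamma^\pm\big(\rho(t_a/R)\,\tilde g_a\big)
\end{equation}
lies in $N$ over the support of $\beta$. Outside this support, (\ref{eq:mod}) agrees with $\iota_\kappa(Q)$, and so do the generating functions.

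\smallskip
\emph{Step 2: the pinched Lagrangian.}
Take $\kappa=0$, so that $a_0=0$, and insert (\ref{eq:mod}) with $a=a_1$ and $R=1$ at every fold. By Lemma \ref{lem:model} (3) we get a pinched Lagrangian $L_*$ with $m$ pinch points. Its regular part is connected because $X$ is connected.

By (\ref{eq:N}), $\psi(L_*)\cap L_*=\psi(X)\cap X$ consists of circles of clean intersection. Their normal bundles in $L_*$ are trivial since $Q$ is orientable. Proposition \ref{prop:remove} gives $\phi$ with $\|\phi\|<\E/2$ and $\phi\psi(L_*)\cap L_*=\emptyset$. Hence $e(L_*)<\E$. Fix a neighborhood $U$ of $L_*$ in which every compact set has displacement energy less than $\E$.

\smallskip
\emph{Step 3: the isotopy.}
Now let $\kappa>0$ be so small that $a_0<a_1$. Let $X'_\kappa$ be obtained from $\iota_\kappa(Q)$ by inserting (\ref{eq:mod}) with $a=a_0$ and a small $R=R_0\leq1/3$ at every fold. By Lemma \ref{lem:model} (2), it is $\iota_\kappa(Q)$ with neutral necks at the $p_j$. Its double points are the $q_j$.

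We increase $R$ from $R_0$, and determine $a$ by
\begin{equation}\label{eq:const}
a^3v(R)=\tfrac4{27}\,a_0^3.
\end{equation}
We stop at the first value $R=R_1$ for which $a=a_1$. By Lemma \ref{lem:model} (1), this gives a family of Lagrangian immersions with one transverse double point in the chart.

The family lifts to a compactly supported regular homotopy of Legendrians, with fronts $\pm\rho(t_a/R)\tilde g_a$. So it is exact. Its Hamiltonian on the two sheets is plus or minus the derivative of the generating function along the family. At the double point this is the derivative of the critical value, which vanishes by (\ref{eq:const}). By Lemma \ref{lem:ext}, the family is induced by a Hamiltonian isotopy of $M$.

Doing this at every fold, we find that $X'_\kappa$ is Hamiltonian isotopic to the immersed Lagrangian $X''_\kappa$ with parameters $(a_1,R_1)$. As $\kappa\to0$ we have $a_0\to0$, and then $R_1\to1$ by (\ref{eq:const}). Also the charts converge. Therefore $X''_\kappa$ converges to $L_*$ in the Hausdorff topology, and it lies in $U$ for small $\kappa$. Thus $e(X'_\kappa)<\E$.

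Finally, insert neutral necks at the $q_j$. If they are small enough, the result still has displacement energy less than $\E$. It is a neutral surgery of $\iota_\kappa(Q)$, so it is Hamiltonian isotopic to $L_\kappa$ by Lemma \ref{lem:neck} (1). \qed

\subsection{Proof of Theorem \ref{thm:crit}}
Let $A_\kappa$ be the deformation of $A$, and order the sheets at each fold as $(A,B)$. Both are special, so $\theta_2+\theta_3=\pi$ there. By Lemma \ref{lem:normal}, for small $\kappa>0$ the angles from $A_\kappa$ to $B$ have sum $\pi$ at $p_j$ and $2\pi$ at $q_j$. So the Lawlor order is $(A_\kappa,B)$ at $p_j$ and $(B,A_\kappa)$ at $q_j$. In particular Theorem \ref{thm:joyce} applies to $A_\kappa$ and $B$, and gives special Lagrangians $L^t_\kappa$.

The transverse points of $A\cap B$ persist for small $\kappa$. Insert at these points neutral necks for the Lawlor order, depending smoothly on $\kappa\geq0$. We obtain a family of immersions of a closed orientable manifold $Q$. If there are no transverse points, $Q=A\sqcup B$. Otherwise $Q$ is a connected sum of $A$, $B$ and copies of $S^1\times S^2$. Connected sums of graph manifolds are graph manifolds, and a closed orientable graph manifold has a round function \cite{MFS}. So Theorem \ref{thm:fold} applies.

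Given $\E>0$, we conclude that for small $\kappa$ a neutral surgery $L_\kappa$ of $A_\kappa\cup B$ for the Lawlor order has $e(L_\kappa)<\E$. By Theorem \ref{thm:joyce} and Lemma \ref{lem:neck}, $L^t_\kappa$ is Hamiltonian isotopic into any given neighborhood of $L_\kappa$ when $t$ is small. Hence $e(L^t_\kappa)<\E$ for such $t$. We obtain the sequence $L_k$ by choosing $\kappa_k\to0$ and then $t_k$ sufficiently small. \qed

\section{Displaceable special Lagrangian submanifolds}
In this section, we find pairs $A,B$ as in Theorem \ref{thm:crit}, by moving one special Lagrangian until it first touches another. Both will be products of a surface and a circle, and all their intersection points will be folds.

\subsection{First contact}
Let $A_\kappa$, $1\leq\kappa\leq3$, be a smooth family of compact special Lagrangians, and let $B$ be another one. We say that the family \emph{runs into} $B$ if the following hold.
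\begin{enumerate}
\item The evaluation map of the family is transverse to $B$, so that
$$I=\{(\kappa,z)\mid z\in A_\kappa\cap B\}$$
is a compact $1$-manifold.
\item $I$ is non-empty and $A_1\cap B=\emptyset$.
\item The function $\kappa$ on $I$ is Morse, with no critical points on $\partial I$.
\end{enumerate}
These conditions are preserved by $C^2$-small perturbations of the family and of $B$.

\begin{lemma}\label{lem:contact}
Suppose that $A_\kappa$ runs into $B$, and let $\kappa_*$ be the minimum of $\kappa$ on $I$. Then all points of $A_{\kappa_*}\cap B$ are folds, and they are opened by increasing $\kappa$.
\end{lemma}
\begin{proof}
Each such point is a non-degenerate minimum of $\kappa$ in the interior of $I$. By (1), the tangent planes of $A_{\kappa_*}$ and $B$ meet exactly in the line tangent to $I$. Write the difference of the generating functions as $h(x_1,\kappa)$ plus a non-degenerate quadratic form in $x'$. Then $I=\{\partial_1h=0,\ x'=0\}$, and $\partial_\kappa\partial_1h\neq0$ by (1). Non-degeneracy of the minimum now says that $\partial_1^3h\neq0$. For $\kappa$ slightly larger than $\kappa_*$ there are two nearby points of $I$. They are regular points of $\kappa$, and hence transverse intersections.
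\end{proof}

\subsection{The flat torus}
Let $T^6=\CC^3/\ZZ[i]^3$, with its standard K\"ahler form $\omega_0$ and $\Omega=dz_1\wedge dz_2\wedge dz_3$. On the first two factors we use the coordinates
$$u=x_1+ix_2,\qquad v=y_1-iy_2,$$
which identify them with $E\times E$ for $E=\CC/\ZZ[i]$. We have
$$du\wedge dv=dx_1\wedge dy_1+dx_2\wedge dy_2-i\Imag(dz_1\wedge dz_2).$$
So a complex curve in the coordinates $(u,v)$ is a special Lagrangian surface.

By Abel's theorem there is a unique elliptic function $f$ on $E$ with simple zeros at $\frac14\ZZ$, simple poles at $\frac14\ZZ+\frac i2$, and $f'(0)=1$. By uniqueness, $f$ is odd and $f(\bar u)=\overline{f(u)}$. The function $f(u+\frac14)$ is a multiple of $f(u)$ by a real fourth root of unity. This root is not $1$, since there is no elliptic function of degree one. Hence $f(u+\frac14)=-f(u)$.

For small $r>0$, let $\Sigma\subset E\times E$ be the closure of
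$$\{f(u)f(v)=-r^2\}.$$
It is a smooth connected curve. As $r\to0$, it converges to the union $\Sigma_0$ of the eight elliptic curves on which $u$ or $v$ lies in $\frac14\ZZ$. We define
\begin{equation}\label{eq:AB}
A_\kappa=\{u+\bar v=\tfrac14+r\kappa\}\times\{x_3=\tfrac14\},\qquad B=\Sigma\times\{y_3=\tfrac18\}.
\end{equation}
Then $B$ is special Lagrangian. Each $A_\kappa$ is a flat torus with tangent plane $e^{3\pi i/4}\RR^2\times i\RR$, so it is also special Lagrangian.

\begin{lemma}\label{lem:runs}
For small $r$, the family $A_\kappa$ runs into $B$. The same holds if $\frac18$ is replaced by any other constant.
\end{lemma}
\begin{proof}
The two circles in the third factor meet transversely in one point, so it suffices to consider the first two factors. The torus $\{u+\bar v=\frac14\}$ meets $\Sigma_0$ exactly at the four nodes $(u_0,v_0)\in(\frac14\ZZ/\ZZ)^2$ with $u_0+v_0=\frac14$. Hence for small $r$ all intersections lie near these nodes.

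Near one of them put $u=u_0+rU$ and $v=v_0+rV$. The equations become
$$f(rU)f(rV)=r^2,\qquad U+\bar V=\kappa.$$
They imply $|UV|\leq2$ and $\big||U|-|V|\big|\leq3$, so $(U,V)$ stays in a fixed compact set. On this set the equations converge smoothly, as $r\to0$, to $UV=1$ and $U+\bar V=\kappa$. In other words, the limit is
$$U\big(1+|U|^{-2}\big)=\kappa.$$
Its solutions are $U>0$ with $\kappa=U+U^{-1}$, and they are cut out transversely in the $(U,\kappa)$-space. On them $\kappa$ has a single critical point, a non-degenerate minimum with value $2$. So the three conditions hold in the limit, and therefore for small $r$.
\end{proof}

We fix such an $r$. Lemma \ref{lem:contact} and Theorem \ref{thm:crit} now prove Theorem \ref{thm:main} for the flat torus.

\subsection{A simply connected Calabi-Yau threefold}\label{sec:schoen}
Let $G\cong(\ZZ/2)^2$ act on $T^6$ with generators
$$\sigma_1(z)=(z_1,-z_2,-z_3),\qquad \sigma_2(z)=(-z_1,-z_2,z_3+\tfrac i2).$$
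It preserves $\omega_0$ and $\Omega$. The element $\sigma_2$ acts freely, while $\sigma_1$ and $\sigma_1\sigma_2$ fix disjoint families of elliptic curves. Thus $T^6/G$ has transverse $A_1$ singularities along disjoint curves. Blowing them up gives a projective crepant resolution $\pi:M\to T^6/G$, with exceptional divisor $D$.

The lifts of $\sigma_1$ and $\sigma_1\sigma_2$ to $\CC^3$ which have fixed points generate the whole orbifold fundamental group, since their products give all lattice translations in each of the three factors. So $T^6/G$ is simply connected by \cite{Ar}. The same is then true of $M$, because the exceptional fibres of $\pi$ are spheres. In particular, Ricci-flat K\"ahler metrics on $M$ have holonomy $SU(3)$.

\begin{lemma}\label{lem:quot}
The submanifolds (\ref{eq:AB}) project to embedded special Lagrangians in the flat manifold $M\setminus D$, and the image of the family $A_\kappa$ runs into the image of $B$.
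\end{lemma}
\begin{proof}
On the first two factors, $\sigma_1$ acts by $(u,v)\mapsto(\bar u,\bar v)$ and $\sigma_2$ by $(u,v)\mapsto(-u,-v)$. Both preserve $\Sigma$. So the translates of $B$ are the products of $\Sigma$ with the circles $y_3=\frac18,\frac38,\frac58,\frac78$, and they are disjoint.

The elements $\sigma_1$ and $\sigma_1\sigma_2$ move the circle $x_3=\frac14$ off itself. The element $\sigma_2$ moves $\{u+\bar v=\frac14+r\kappa\}$ off itself. So the translates of $A_\kappa$ are also disjoint. In particular $A_\kappa$ and $B$ avoid the fixed curves and embed in the quotient.

The set $I$ of the quotient is the disjoint union of the corresponding sets for $A_\kappa$ and the four translates of $B$. The claim follows from Lemma \ref{lem:runs}.
\end{proof}

For small $\eta>0$ the class $\pi^*[\omega_0]-\eta[D]$ is K\"ahler. Let $\omega_\eta$ be its Ricci-flat representative. By Tosatti \cite{To}, as $\eta\to0$ these metrics converge smoothly on compact subsets of $M\setminus D$ to the singular Ricci-flat metric of $T^6/G$ in the class $[\omega_0]$. By its uniqueness \cite{EGZ}, this limit is the flat metric $\omega_0$.

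On $M\setminus D$ the form $\omega_\eta-\omega_0$ is exact. Fix a compact domain in $M\setminus D$ containing $B$ and all $A_\kappa$ in its interior. Moser's argument gives embeddings $j_\eta$ of this domain into $M\setminus D$, converging smoothly to the inclusion, with $j_\eta^*\omega_\eta=\omega_0$.

We now deform the special Lagrangians as in \cite{Mc}. Let $S$ be $B$ or one of the $A_\kappa$. In a Weinstein neighborhood of $S$, we look for a function $h$ of mean zero such that $j_\eta^*\Imag\Omega$ vanishes on the graph of $dh$. The integral of this form over any such graph is $\int_S\Imag\Omega=0$. At $\eta=0$ and $h=0$, the linearization of the equation is the Laplacian of $S$. So the implicit function theorem gives a solution for small $\eta$, which depends smoothly on $\kappa$ and tends to zero with $\eta$.

Applying $j_\eta$ to these graphs, we get special Lagrangians $A_\kappa^\eta$ and $B^\eta$ in $(M,\omega_\eta)$ which converge smoothly to $A_\kappa$ and $B$. By Lemma \ref{lem:quot}, $A^\eta_\kappa$ runs into $B^\eta$ for all small $\eta$. Fix one such $\eta$, which may be taken rational. Lemma \ref{lem:contact} and Theorem \ref{thm:crit} apply in $(M,\omega_\eta)$. This completes the proof of Theorem \ref{thm:main}. \qed

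\subsection{Floer theory of the examples}
We finish by proving Corollary \ref{cor:floer}. Let $L$ be one of the submanifolds of Theorem \ref{thm:main}. It is an orientable $3$-manifold, hence spin, and its Maslov class is zero because its phase is constant. If $L$ were unobstructed, its Floer cohomology would be non-zero by \cite[Theorem E]{FOOO}. This is impossible because $L$ is displaceable.

Displaceability also gives the vanishing of the Hochschild and Chevalley-Eilenberg Floer homologies, by \cite[Theorem 1.3]{C}. Every disc with boundary on $L$ has Maslov index zero, so the cyclic Floer homology is non-zero by \cite[Theorem 1.2]{C}. \qed

\end{document}
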